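\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks[3]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\MM}{\mathbb M}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\Ef}{\mathfrak E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cc}{\mathrm{c.c.}}
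\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[The dust limit of wave equations with a strong potential]
{Rigorous justification of the dust limit for wave equations with a strong
potential and for the Einstein--Klein--Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of a wave equation with a strong constraining potential
when the initial velocity is not tangent to the constraint manifold, a problem
studied formally by Keller and Rubinstein. By a Hilbert expansion and a modified
energy, we prove that the solutions converge to a wave map coupled to
relativistic dust, as long as the limit stays smooth. With one normal frequency
no further hypothesis is needed; with several we assume finitely many
non-resonance conditions. The proof extends to quasilinear systems. It shows,
without symmetry or smallness, that solutions of the Einstein--Klein--Gordon
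system converge to a solution of the Einstein--dust system as the mass tends to
infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A constraint in mechanics or field theory is often the idealization of a steep
potential well. If the motion starts along the bottom of the well, one expects to
recover the constrained equations as the well narrows. If the initial velocity
has a transverse component, a finite amount of energy is stored in small and fast
oscillations, and this energy acts on the slow motion. The effect is well
understood for finitely many degrees of freedom. For a field, the stored energy
also moves in space, and formal expansions predict that it moves like
\emph{dust}, a relativistic fluid without pressure. We prove this prediction for
two models, which turn out to be cases of one quasilinear system.

We use the following conventions. The indices $\mu,\nu$ run from $0$ to $d$, the
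indices $i,j$ in derivatives run from $1$ to $d$, and both are summed when
repeated. Sums over $\al,\beta$ are written out. We put $\pa_0=\pa_t$, and
$\pa w$ collects all first derivatives of $w$, including $\pa_tw$. The spatial
$L^2$ norm is $\|\cdot\|$, and $\cc$ stands for the complex conjugate of the
preceding term. Constants $C$ do not depend on $\ve$.

\subsection{Wave motion in a strong potential}
Consider, for $u:[0,T]\times\T^d\to\R^N$ with $d\ge1$,
\begin{equation}\label{KR}
\pa_t^2u-\Delta u+\ve^{-2}\nabla V(u)=0,\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The potential $V$ is smooth and $\nabla V$ vanishes on a compact submanifold $M$
without boundary. We assume that its Hessian $H$ has the form
\begin{equation}\label{spec}
H(q)=\sum_{\al=1}^m\om_\al(q)^2P_\al(q),\qquad 0<\om_1(q)<\dots<\om_m(q),
\qquad q\in M.
\end{equation}
Here $\om_\al$ and $P_\al$ are smooth, and the $P_\al(q)$ are the orthogonal
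projections onto mutually orthogonal spaces $E_\al(q)$ which span the normal space
of $M$. We write $P_0(q)$ for the projection onto $T_qM$ and put $\om_0=0$. The
data are smooth and independent of $\ve$. The map $u_0$ takes values in $M$, and
$u_1$ is \emph{arbitrary}.

For the ordinary differential equation, Rubin and Ungar \cite{RU} found that the
normal part of $u_1$ produces an additional force in the limit when the frequency
varies along $M$. Takens \cite{Tak} and Bornemann \cite{Bor} developed the theory
in higher codimension, where resonances between the $\om_\al$ play a role. Keller
and Rubinstein \cite{KR} studied the wave equation by a formal multiple-scale
expansion, which couples the motion along $M$ to the phase and amplitude of the
transverse oscillation. In our notation, and with several frequencies, such an
expansion leads to the following system for a map $p$ into $M$, phases
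$\theta_\al$ and densities $\rho_\al$:
\begin{equation}\label{WD}
\left\{
\begin{aligned}
&P_0(p)(\pa_t^2p-\Delta p)+\sum_\al\rho_\al\,\om_\al(p)\nabla_M\om_\al(p)=0,\\
&(\pa_t\theta_\al)^2-|\nabla\theta_\al|^2=\om_\al(p)^2,\qquad \pa_t\theta_\al>0,\\
&\pa_t(\rho_\al\pa_t\theta_\al)-\nabla\cdot(\rho_\al\nabla\theta_\al)=0.
\end{aligned}\right.
\end{equation}
This is a wave map coupled to $m$ species of irrotational dust, whose particles
have the masses $\om_\al(p)$. The initial values are
\begin{equation}\label{WDdata}
p=u_0,\qquad \pa_tp=P_0u_1,\qquad \theta_\al=0,\qquad
\rho_\al=\frac{|P_\al u_1|^2}{2\om_\al(u_0)^2}.
\end{equation}
The polarization $b_\al\in E_\al(p)$ of the oscillation then solves the linear
transport equation
\begin{equation}\label{pol}
P_\al\big(2\pa_t\theta_\al\pa_t-2\nabla\theta_\al\cdot\nabla
+(\pa_t^2-\Delta)\theta_\al\big)b_\al=0,\qquad
b_\al|_{t=0}=\frac{P_\al u_1}{\om_\al(u_0)}.
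\end{equation}
Taking the scalar product with $b_\al$ shows that $\rho_\al=\frac12|b_\al|^2$.

\subsection{The Einstein--Klein--Gordon system}
A self-gravitating real scalar field of mass $1/\ve$ in $3+1$ dimensions, with
signature $(-,+,+,+)$, obeys
\begin{equation}\label{EKG}
\Ric(g)=d\varphi\otimes d\varphi+\tfrac12\ve^{-2}\varphi^2g,\qquad
\Box_g\varphi=\ve^{-2}\varphi.
\end{equation}
We prescribe on a closed orientable $3$-manifold $\Sigma$ a metric $\gamma$, a
second fundamental form $\kappa$, the value $\varphi=0$, and the normal derivative
$\varphi_1$ of $\varphi$. The constraint equations are then
\[
R(\gamma)-|\kappa|^2+(\operatorname{tr}\kappa)^2=\varphi_1^2,\qquad
\operatorname{div}\kappa-d\operatorname{tr}\kappa=0.
\]
They do not contain $\ve$. They are also the constraints for dust of density
$\frac12\varphi_1^2$ whose velocity is normal to $\Sigma$. The dust development
exists locally \cite{FB,CB}. Until the geodesics normal to $\Sigma$ focus, it has
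the form $\bar g=-dt^2+\gamma_t$, where
\begin{equation}\label{ED}
\Ric(\bar g)=\tfrac12b^2\big(dt\otimes dt+\tfrac12\bar g\big),\qquad
b=\varphi_1\Big(\frac{\det\gamma_0}{\det\gamma_t}\Big)^{1/4}.
\end{equation}
That a heavy scalar field behaves like dust is the basis of scalar field models
of dark matter \cite{Tur,HOTW}. For homogeneous spacetimes this is a question
about ordinary differential equations; see Rendall \cite{Ren}.

\subsection{Motivations and main results}
Equation \eqref{KR} is the penalization used by Shatah \cite{Sha} and Freire
\cite{Fre} to construct weak wave maps into spheres and homogeneous spaces. Reall
and Warnick \cite{RW} justified an effective theory for a heavy field with a
rotationally symmetric potential. For such symmetric potentials the frequencies
are constant on $M$, so the force in \eqref{WD} vanishes. Salvi \cite{Sal}
obtained charged dust from the Klein--Gordon--Maxwell system by a modulated energy
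argument for a complex field, which has a conserved charge. In general relativity,
the constructions of Huneau and Luk \cite{HL} and of Touati \cite{Tou}, motivated
by Burnett's conjecture \cite{Bur}, produce \emph{null} dust from massless waves.
We know of no earlier proof of convergence from \eqref{KR} to \eqref{WD} with a
nonzero force, or from \eqref{EKG} to \eqref{ED} without symmetry.

Let $e_1,\dots,e_m$ be the standard basis of $\mathbb Z^m$, and put $e_0=0$ and
$|k|=\sum_\al|k_\al|$. We call a solution of \eqref{WD} \emph{non-resonant} if, at
every point,
\begin{equation}\label{NR}
G(k\cdot d\theta,k\cdot d\theta)\ne\om_\beta(p)^2\quad\text{for }
0\le\beta\le m,\ \ k\in\mathbb Z^m\setminus\{\pm e_\beta\},\ \ |k|\le2d+20,
\end{equation}
where $G(\xi,\xi)=\xi_0^2-\xi_1^2-\dots-\xi_d^2$. If $m=1$, the left side equals
$k^2\om_1^2$ and \emph{\eqref{NR} always holds}. This covers every hypersurface
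$M$. If $m\ge2$, it holds for a positive time whenever $l\cdot\om(u_0(x))\neq0$
for all $x$ and all $l\in\mathbb Z^m$ with $0<|l|\le2d+21$. We have not tried to
lower these orders.

\begin{theorem}\label{thm:KR}
The problem \eqref{WD}--\eqref{WDdata} has a unique smooth solution for a positive
time. Let $[0,T]$ be any interval on which this solution is smooth and
non-resonant. Then there are $\ve_0,C>0$ such that, for $0<\ve<\ve_0$, the problem
\eqref{KR} has a unique smooth solution $u^\ve$ on $[0,T]$, and
\[
u^\ve=p+\ve\sum_{\al}b_\al\sin\frac{\theta_\al}{\ve}+u_R^\ve,\qquad
\sup_{[0,T]\times\T^d}\big(|u^\ve_R|+\ve|\pa u^\ve_R|\big)\le C\ve^2.
\]
\end{theorem}

If $\bar p$ is the wave map with data $(u_0,P_0u_1)$, then \eqref{WD} gives
\[
\pa_t^2(p-\bar p)|_{t=0}=-\frac12\sum_\al|P_\al u_1|^2\,\nabla_M\log\om_\al(u_0).
\]
Whenever the right side is not identically zero, the penalized solutions converge
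uniformly to a smooth map which is not a wave map. This already happens for the
unit sphere, with $V=\frac18\om(u)^2(|u|^2-1)^2$ and $\om>0$ not constant on the
sphere.

\begin{theorem}\label{thm:EKG}
Let $\Sigma$ be a closed orientable $3$-manifold and $\varphi_1\in
C^\infty(\Sigma)$. Let $\bar g=-dt^2+\gamma_t$ be a smooth solution of \eqref{ED}
on $[0,T]\times\Sigma$, which induces $(\gamma,\kappa)$ at $t=0$. Then there are
$\ve_0,C>0$ such that, for $0<\ve<\ve_0$, the system \eqref{EKG} has a smooth
solution $(g^\ve,\varphi^\ve)$ on $[0,T]\times\Sigma$ with the data
$(\gamma,\kappa,0,\varphi_1)$, and
\[
\|g^\ve-\bar g\|_{C^l}+\Big\|\varphi^\ve-\ve b\sin\frac t\ve\Big\|_{C^l}
\le C\ve^{2-l},\qquad l=0,1,
\]
where the norms are taken over $[0,T]\times\Sigma$.
\end{theorem}

The density may vanish in both theorems. Since $g^\ve\to\bar g$ in $C^1$, a closed
trapped surface of the dust spacetime is also trapped for $g^\ve$ when $\ve$ is
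small. The theorems say nothing after the first singularity of the limit, such as
a caustic of the dust, and Theorem \ref{thm:KR} does not cover the crossing of a
resonance when $m\ge2$.

We now outline the proof. It starts from the method of Li and Wang \cite{LW} for
the uniaxial limit of the inertial Qian--Sheng model, which builds on \cite{WZZ}.
One constructs a Hilbert expansion and estimates the remainder $w$ by an energy
that contains $\ve^{-2}Hw\cdot w$. Since $H$ depends on time, the derivative of
this energy has a singular term. The idea of \cite{LW} is to write that term as a
pairing with $\ve^{-2}Hw$, by inverting $H$ on its range, and then to use the
equation to turn it into the time derivative of a correction to the energy. We use
this in Lemma \ref{lem:energy}.

The expansion in \cite{LW} has no fast oscillation. Ours does, and the linearized
equation becomes
\[
\Box w+\ve^{-2}Hw+\ve^{-1}Bw=\cdots,
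\]
where $B$ oscillates with the phases $\theta_\al/\ve$. On the tangential part of
$w$ the new term is singular, and a direct estimate allows growth like
$e^{Ct/\ve}$. Part of this term is exactly resonant, so no algebraic inversion
removes it. We write that part as the derivative of a phase shift $\eta_\al$ along
the dust trajectories, and subtract the corresponding shift of the approximate
solution. This appears to lose a derivative: $\eta_\al$ is transported with a
source in $H^1$, while $\Box\eta_\al$ enters the equation. We therefore use the
equation a second time. The source is tangential, so its d'Alembertian contains no
singular term, and $\|\Box\eta_\al\|^2$ can be added to the energy. Because the
trajectories are timelike, this quantity controls all second derivatives of
$\eta_\al$. The outcome is Proposition \ref{prop:linear}, an $L^2$ estimate that
is uniform in $\ve$.

Several ingredients have precedents. Letting the phase depend on the perturbation
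goes back to Grenier \cite{Gre} and to Cheverry, Gu\`es and M\'etivier
\cite{CGM}. Removing non-resonant terms by a change of unknown is standard in
geometric optics \cite{JMR}, and so is closing the nonlinear estimate with an
expansion of high order \cite{Gue}. The gain of a derivative is akin to those in
the Cauchy theory of dust \cite{FB} and in the analysis of the eikonal equation in
\cite{KlR}.

\section{The Hilbert expansion}

In this section we introduce a system that contains both models, derive its limit,
and construct approximate solutions of high order.

\subsection{The general system and the linearized potential}\label{sec:general}
Let $\Sigma$ be a closed $d$-manifold with a volume form and a global frame
$\pa_1,\dots,\pa_d$. The fields $\pa_i$ need not commute; their commutators and
divergences only contribute terms of lower order. For $y$ with values in an open
set $\mathcal O\subset\R^N$, consider
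\begin{equation}\label{sys}
\begin{gathered}
\CP^\ve(y):=G^{\mu\nu}(y)\pa_\mu\pa_\nu y+\ve^{-2}\CV(y)-\CQ(t,x,y,\pa y)=0,\\
(y,\pa_ty)|_{t=0}=(y_0,y_1).
\end{gathered}
\end{equation}
All coefficients and data are smooth and independent of $\ve$, and we assume:
\begin{itemize}
\item[(A1)] The matrix $(G^{\mu\nu})$ is symmetric, $G^{00}>0$, and $(G^{ij})$ is
negative definite. The function $\CQ$ is a polynomial of degree at most two in
$\pa y$.
\item[(A2)] The map $\CV$ vanishes on a submanifold $\CM\subset\mathcal O$, and
$H=D\CV$ has the form \eqref{spec} on $\CM$.
\item[(A3)] The map $y_0$ takes values in $\CM$.
\end{itemize}
A covector $\xi$ is timelike if $G(\xi,\xi)>0$. We write $P^\perp=\Id-P_0$, and
$\Pi$ for the nearest point projection onto $\CM$. Differentiating
$HP_\al=\om_\al^2P_\al$ in a tangent direction $\tau$, and applying $P_\al$, gives
\begin{equation}\label{HF}
P_\al\,D^2\CV(q)[\tau,a]=(\pa_\tau\om_\al^2)\,a,\qquad
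\tau\in T_q\CM,\quad a\in E_\al(q).
\end{equation}

Equation \eqref{KR} is the case $\CV=\nabla V$, $\CQ=0$, with $G$ the Minkowski
form.

For \eqref{EKG} we choose a global frame on $\Sigma$, which exists on every closed
orientable $3$-manifold. We use the wave gauge relative to $\bar g$, defined by the
vector field $\CW^\lambda=g^{\mu\nu}(\Gamma^\lambda_{\mu\nu}(g)
-\Gamma^\lambda_{\mu\nu}(\bar g))$. The reduced equations are
\begin{equation}\label{red}
2\Ric(g)-\mathscr L_{\CW}g=2\,d\varphi\otimes d\varphi+\ve^{-2}\varphi^2g,\qquad
-\Box_g\varphi+\ve^{-2}\varphi=0,
\end{equation}
where $\mathscr L$ is the Lie derivative. In frame components,
$2\Ric(g)-\mathscr L_\CW g$ equals $-g^{\mu\nu}\pa_\mu\pa_\nu g$ plus a polynomial
of degree two in $\pa g$ \cite[Ch.~VI]{CB}. Near $\bar g$, the system \eqref{red}
is thus of the form \eqref{sys}, with
\[
y=(g,\varphi),\qquad G=-g^{-1},\qquad \CV(y)=(-\varphi^2g,\varphi),\qquad
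\CM=\{\varphi=0\}.
\]
Here $H$ is the projection onto the last component, so $m=1$ and $\om_1=1$. We take
$y_0=(\bar g,0)|_{t=0}$ and $y_1=(\pa_t\bar g|_{t=0},\varphi_1)$.

\subsection{The Hilbert expansion and the limit system}
We look for approximate solutions $U(t,x,\Theta(t,x)/\ve)$, where
$\Theta=(\Theta_1,\dots,\Theta_m)$ and, for $\sigma\in(\R/2\pi\mathbb Z)^m$,
\begin{equation}\label{ansatz}
U=q+\ve r+\ve^2W(t,x,\sigma),\qquad r=\sum_\al r_\al,\qquad
r_\al=a_\al e^{i\sigma_\al}+\cc
\end{equation}
We require $q(t,x)\in\CM$ and $a_\al(t,x)\in E_\al(q)\otimes\mathbb C$. Put
\[
\delta_\mu=\sum_\al\pa_\mu\Theta_\al\,\pa_{\sigma_\al},\qquad
\DD_\mu=\pa_\mu+\ve^{-1}\delta_\mu,
\]
\[
\Box_q=G^{\mu\nu}(q)\pa_\mu\pa_\nu,\qquad
X_\al=G^{\mu\nu}(q)\pa_\mu\Theta_\al\,\pa_\nu .
\]
The error made in \eqref{sys} is the value at $\sigma=\Theta/\ve$ of
\[
\CR=G^{\mu\nu}(U)\DD_\mu\DD_\nu U+\ve^{-2}\CV(U)-\CQ(t,x,U,\DD U).
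\]
Since $\CV(q)=0$ and $H(q)r_\al=\om_\al(q)^2r_\al$, Taylor's formula gives
\begin{equation}\label{res}
\CR=-\ve^{-1}\sum_\al\CG_\al r_\al+\CF,\qquad
\CG_\al=G(q)(d\Theta_\al,d\Theta_\al)-\om_\al(q)^2 .
\end{equation}
The term $\CF$ is a differential expression in $(q,\Theta,a,W)$ which is smooth in
$\ve$ near $\ve=0$, and
\begin{equation}\label{F0}
\CF|_{\ve=0}=\MM W+\Box_qq
+\sum_\al\Big(i\big(2X_\al a_\al+(\Box_q\Theta_\al)a_\al\big)e^{i\sigma_\al}+\cc\Big)
+\CN,
\end{equation}
where $\MM=G^{\mu\nu}(q)\delta_\mu\delta_\nu+H(q)$ and
\[
\CN=(DG^{\mu\nu}(q)r)\,\delta_\mu\delta_\nu r+\tfrac12D^2\CV(q)[r,r]
-\CQ(t,x,q,\pa q+\delta r).
\]

On the Fourier mode $e^{ik\cdot\sigma}$, the operator $\MM$ acts as the matrix
$H-G(k\cdot d\Theta,k\cdot d\Theta)\Id$. If $\CG_\al=0$, its range therefore has no
component along $T_q\CM$ for $k=0$, and none along $E_\al$ for $k=\pm e_\al$. These
components of a trigonometric polynomial will be called its \emph{resonant part}.

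The limit system says that $\CG_\al$ and the resonant part of \eqref{F0} vanish for
the leading terms
\begin{equation}\label{lead}
q=p,\qquad\Theta=\theta,\qquad a_\al=\frac{b_\al}{2i},\qquad\text{that is,}\quad
r=\sum_\al b_\al\sin\sigma_\al .
\end{equation}
The terms of $\CN$ that are quadratic in $r$ have the frequencies
$\pm e_\al\pm e_\beta$, so they do not contribute to the modes $\pm e_\al$. Let
$\langle\cdot\rangle$ be the mean in $\sigma$, and let $\CQ^\mu$ be the derivative
of $\CQ$ with respect to $\pa_\mu y$ at $(t,x,p,\pa p)$. The limit system is
\begin{equation}\label{limit}
\left\{
\begin{aligned}
&P_0\big(\Box_pp+\langle\CN\rangle\big)=0,&& p\in\CM,\\
&G(p)(d\theta_\al,d\theta_\al)=\om_\al(p)^2,\\
&P_\al\big(2X_\al+\Box_p\theta_\al-\pa_\mu\theta_\al\,\CQ^\mu\big)b_\al=0,
&& b_\al\in E_\al(p),
\end{aligned}\right.
\end{equation}
and its initial conditions are
\begin{equation}\label{limitdata}
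p=y_0,\quad\pa_tp=P_0y_1,\quad\theta_\al=0,\quad\pa_t\theta_\al>0,\quad
(\pa_t\theta_\al)\,b_\al=P_\al y_1 .
\end{equation}

\begin{proposition}\label{prop:ident}
For \eqref{KR}, the problem \eqref{limit}--\eqref{limitdata} is equivalent to
\eqref{WD}--\eqref{pol}. For \eqref{red}, it is solved by $p=(\bar g,0)$,
$\theta_1=t$, $b_1=(0,b)$.
\end{proposition}

\begin{proof}
In the first case $\langle\CN\rangle=\frac14\sum_\al D^2\CV[b_\al,b_\al]$. As
$D^2\CV=D^3V$ is symmetric in its three arguments, \eqref{HF} gives
\[
P_0\langle\CN\rangle=\frac14\sum_\al|b_\al|^2\nabla_M\om_\al^2
=\sum_\al\rho_\al\om_\al\nabla_M\om_\al,\qquad\rho_\al=\frac12|b_\al|^2 .
\]
The last line of \eqref{limit} is \eqref{pol}, which implies the last line of
\eqref{WD}. Conversely, given a solution of \eqref{WD}--\eqref{WDdata}, define
$b_\al$ by \eqref{pol}. Then $\frac12|b_\al|^2$ and $\rho_\al$ solve the same linear
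transport problem, so they agree.

In the second case $G$ does not depend on $\varphi$, so $DG\,r=0$. Also $\CW=0$ for
$g=\bar g$. The first line of \eqref{limit} becomes
\[
2\Ric(\bar g)=2\langle\cos^2\sigma\rangle\,b^2\,dt\otimes dt
+\langle\sin^2\sigma\rangle\,b^2\,\bar g,
\]
which is the first equation of \eqref{ED}. The second line is
$\bar g^{-1}(dt,dt)=-1$. The third is
$2\bar g^{-1}(dt,db)+b\,\Box_{\bar g}t=0$, that is,
$\pa_t(b(\det\gamma_t)^{1/4})=0$. The conditions \eqref{limitdata} hold by the
choice of $y_0,y_1$.
\end{proof}

Both main theorems will follow from the next one.

\begin{theorem}\label{thm:general}
Assume {\rm(A1)--(A3)}. Let $(p,\theta,b)$ be a smooth solution of
\eqref{limit}--\eqref{limitdata} on $[0,T]\times\Sigma$ which satisfies \eqref{NR}
with $G=G(p)$. For small $\ve>0$, the problem \eqref{sys} has a unique smooth
solution $y^\ve$ on $[0,T]\times\Sigma$, and
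\[
\Big\|y^\ve-p-\ve\sum_\al b_\al\sin\frac{\theta_\al}\ve\Big\|_{C^l([0,T]\times\Sigma)}
\le C\ve^{2-l},\qquad l=0,1.
\]
\end{theorem}

\subsection{Existence of the Hilbert expansion}
Fix $(p,\theta,b)$ as in Theorem \ref{thm:general}, and put $K=2d+18$. In this
subsection, $O(\ve^j)$ refers to bounds on all derivatives in $(t,x,\sigma)$.

\begin{proposition}\label{prop:Hilbert}
There are $(q,\Theta,a,W)$ as in \eqref{ansatz}, smooth in $(\ve,t,x,\sigma)$ for
$\ve$ near $0$ and $t\in[0,T]$, such that
\begin{equation}\label{close}
q=p+O(\ve^2),\qquad\Theta=\theta+O(\ve^2),\qquad a_\al=\frac{b_\al}{2i}+O(\ve),
\end{equation}
and $\CG_\al=O(\ve^{K+1})$, $\CR=O(\ve^K)$. Moreover $\Theta=0$ at $t=0$, and
$(U,\DD_0U)=(y_0,y_1)+O(\ve^{K+1})$ at $t=0$, $\sigma=0$.
\end{proposition}

\begin{proof}
We use polynomials in $\ve$,
\[
\pi=\sum_{j\ge1}\ve^j\pi_j,\quad\Theta=\theta+\sum_{j\ge1}\ve^j\eta_j,\quad
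\tilde a_\al=\frac{b_\al}{2i}+\sum_{j\ge1}\ve^ja_{\al,j},\quad
W=\sum_{j\ge0}\ve^jW_j,
\]
and set $q=\Pi(p+\pi)$ and $a_\al=P_\al(q)\tilde a_\al$. The coefficients are
subject to $\pi_j\in T_p\CM$, $a_{\al,j}\in E_\al(p)\otimes\mathbb C$ and
$\eta_j|_{t=0}=0$. Each $W_j$ is a real trigonometric polynomial of degree at most
$j+2$ without resonant part, the latter being defined by the projections at $p$.
We show by induction on $j\le K$ that there is a unique choice of the coefficients
of order at most $j$ for which
\begin{equation}\label{Cj}
\begin{gathered}
\CG_\al,\ \CF=O(\ve^{j+1}),\\
P_0(U-y_0),\ \ \ve^{-1}P^\perp(U-y_0),\ \ \DD_0U-y_1=O(\ve^{j+1})
\quad\text{at }t=0,\ \sigma=0.
\end{gathered}
\end{equation}
In the second line the projections are taken at $y_0$.

{\it Step 1. Degrees, and the case $j=0$.} Consider the functions whose $l$-th
Taylor coefficient in $\ve$ is, for each $l$, a trigonometric polynomial of degree
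at most $l$. This class contains $U$. It is stable under $\ve\DD_\mu$, under
products, and under composition with smooth functions. By (A1) it contains
$\ve^2\CR$, and hence $\ve^2\CF$. So the coefficient of $\ve^j$ in $\CF$ has degree
at most $j+2$.

From now on in this proof, $\MM$, $X_\al$ and the projections are formed with
$(p,\theta)$. By \eqref{NR}, $\MM$ is a bijection on the trigonometric polynomials
of degree at most $j+2$ without resonant part, for every $j\le K$. For $j=0$, the
system \eqref{limit} shows that $\CG_\al=0$ and that \eqref{F0} has no resonant
part. Thus $\CF|_{\ve=0}=0$ determines $W_0$. At $t=0$, $\sigma=0$ we have
$U=y_0+\ve^2W_0$ and $\DD_0U=y_1+O(\ve)$, by \eqref{limitdata}.

{\it Step 2. The equations of order $j\ge1$.} Suppose \eqref{Cj} holds with $j-1$
in place of $j$. Adding the terms of order $j$ changes $\CG_\al$ and $\CF$ by
$\ve^j$ times their linearizations at $\ve=0$, up to $O(\ve^{j+1})$. The
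linearization of $\CG_\al$ is $2X_\al\eta_{\al,j}-c_\al\cdot\pi_j$, where the
tangent vector $c_\al$ is defined by
\begin{equation}\label{c}
c_\al\cdot\tau=\pa_\tau\om_\al^2-(DG\,\tau)(d\theta_\al,d\theta_\al),\qquad
\tau\in T_p\CM .
\end{equation}
The linearization of \eqref{F0} is
\[
\MM W_j+\Box_p\pi_j+\sum_\al\Big(\big(2iX_\al a_{\al,j}
+\tfrac12(\Box_p\eta_{\al,j})b_\al\big)e^{i\sigma_\al}+\cc\Big)+\ell .
\]
Here $\ell$ is a trigonometric polynomial of degree at most two, whose coefficients
are real-linear functions of $\pi_j,\pa\pi_j,\pa\eta_j,a_{\cdot,j}$. The resonant
part does not contain $W_j$. We must therefore solve
\begin{equation}\label{lin}
\left\{
\begin{aligned}
&2X_\al\eta_{\al,j}-c_\al\cdot\pi_j=f_\al,\\
&P_0\big(\Box_p\pi_j+\ell_0\big)=P_0f_0,\\
&P_\al\big(2iX_\al a_{\al,j}+\tfrac12(\Box_p\eta_{\al,j})b_\al+\ell_{e_\al}\big)
=P_\al f_\al',
\end{aligned}\right.
\end{equation}
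where $\ell_k$ are the Fourier coefficients of $\ell$, and $f_\al,f_0,f'_\al$ are
known smooth functions. By Lemma \ref{lem:lwp}(ii), this system has a unique smooth
solution on $[0,T]$ once $\pi_j$, $P_0\pa_t\pi_j$ and $a_{\al,j}$ are prescribed at
$t=0$. The non-resonant part of the equation then determines $W_j$.

{\it Step 3. The initial values.} At $t=0$, $\sigma=0$, the new terms change $U$ by
\[
\ve^j\pi_j+\ve^{j+1}\Big(2\sum_\al\operatorname{Re}a_{\al,j}
+\text{terms determined by }\pi_j\Big)+O(\ve^{j+2}).
\]
Hence the condition on $P_0(U-y_0)$ determines $\pi_j(0)$, and then the condition
on $P^\perp(U-y_0)$ determines each $\operatorname{Re}a_{\al,j}(0)$. The first line
of \eqref{lin} now gives $\pa_t\eta_j(0)$. The change in $\DD_0U$ is
\[
\ve^j\Big(P_0\pa_t\pi_j-2\sum_\al\pa_t\theta_\al\operatorname{Im}a_{\al,j}
+\text{terms determined by }\pi_j,\pa_t\eta_j\Big)+O(\ve^{j+1}).
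\]
As $\pa_t\theta_\al(0)>0$, the last condition in \eqref{Cj} determines
$P_0\pa_t\pi_j(0)$ and $\operatorname{Im}a_{\al,j}(0)$. None of these values
involves $W_j$. This completes the induction.

{\it Step 4. Parity.} Take $j=K$. Then $\CR=O(\ve^K)$ by \eqref{res}. The
substitution
\[
(\pi,\Theta,\tilde a,W)\longmapsto
\big(\pi(-\ve),\ \Theta(-\ve),\ -\overline{\tilde a(-\ve)},\ W(-\ve,-\sigma)\big)
\]
replaces $U(\ve,\sigma)$ by $U(-\ve,-\sigma)$. It preserves the leading terms
\eqref{lead}, the restrictions on the coefficients, and the conditions \eqref{Cj}.
By uniqueness it fixes our solution. So $\pi$ and $\Theta$ are even in $\ve$, which
gives \eqref{close}.
\end{proof}

\section{The estimate for the remainder}

Let $(q,\Theta,a,W)$ be given by Proposition \ref{prop:Hilbert}, and put
$y_a=U(t,x,\Theta/\ve)$. In this section $H$, $P_\al$, $\om_\al$, $X_\al$ and
$c_\al$ are formed with $(q,\Theta)$. All their derivatives are bounded uniformly
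in $\ve$. Functions of $\sigma$ are evaluated at $\Theta/\ve$, and $O(\cdot)$
denotes a pointwise bound. We set
\[
\Box=G^{\mu\nu}(y_a)\pa_\mu\pa_\nu .
\]
The coefficients of $\Box$ equal $G(q)+O(\ve)$ and have bounded first derivatives.
We always take $\ve$ small.

\subsection{The system for the remainder}
Let $\CL$ be the linearization of $\CP^\ve$ at $y_a$. We have
\[
y_a=q+\ve r+O(\ve^2),\qquad\pa y_a=O(1),\qquad
\pa_\mu\pa_\nu y_a=-\ve^{-1}\sum_\al\pa_\mu\Theta_\al\pa_\nu\Theta_\al\,r_\al+O(1).
\]
It follows that
\begin{equation}\label{L}
\CL w=\Box w+\ve^{-2}Hw+\ve^{-1}Bw+A^\mu\pa_\mu w+Aw
\end{equation}
with uniformly bounded matrices $A^\mu$ and $A$, where
\[
B=\sum_\al\big(B_\al e^{i\Theta_\al/\ve}+\cc\big),\qquad
B_\al w=D^2\CV(q)[a_\al,w]-(DG(q)w)(d\Theta_\al,d\Theta_\al)\,a_\al .
\]
By \eqref{HF} and \eqref{c}, the resonant part of $BP_0$ is parallel to the
amplitude:
\begin{equation}\label{resB}
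P_\al B_\al P_0z=(c_\al\cdot z)\,a_\al,\qquad Hc_\al=0 .
\end{equation}
To remove the rest of $BP_0$, define
\[
S=\sum_\al\big(S_\al e^{i\Theta_\al/\ve}+\cc\big),\qquad
S_\al=\sum_{0\le\beta\le m,\ \beta\ne\al}\frac{P_\beta B_\al P_0}{\om_\al^2-\om_\beta^2}.
\]
Then
\begin{equation}\label{S}
(H-\om_\al^2)S_\al=-(\Id-P_\al)B_\al P_0,\qquad SH=0 .
\end{equation}
The resonant part will be removed by means of the infinitesimal phase shifts
\[
Z_\al=\ve^{-1}\pa_{\sigma_\al}U=\pa_{\sigma_\al}r_\al+\ve\,\pa_{\sigma_\al}W .
\]
The coefficients in the definition of $\CR$ do not depend on $\sigma$, so
$\CL Z_\al=\ve^{-1}\pa_{\sigma_\al}\CR$. Thus
\begin{equation}\label{Z}
Z_\al=O(1),\qquad\CL Z_\al=O(1),\qquad
\pa_\nu Z_\al=-\ve^{-1}\pa_\nu\Theta_\al\,r_\al+O(1).
\end{equation}

The covectors $d\Theta_\al$ and $dt$ are timelike, so the $\pa_t$-component
$X_\al^0$ of $X_\al$ does not vanish. It is bounded below by a positive constant,
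uniformly in $\ve$. We use the pointwise quantities
\[
[z]=|z|+|\pa z|+\ve^{-1}|P^\perp z|,\qquad
|\eta|_2=|\eta|+|\pa\eta|+|\pa^2\eta| .
\]

\begin{lemma}\label{lem:decomp}
Every smooth $w:[0,T']\times\Sigma\to\R^N$ with $T'\le T$ can be written as
\begin{equation}\label{decomp}
w=(\Id+\ve S)z+\sum_\al\eta_\al Z_\al,\qquad 2X_\al\eta_\al=c_\al\cdot z,\qquad
\eta_\al|_{t=0}=0,
\end{equation}
with smooth $z$ and $\eta_\al$. These functions satisfy
\begin{equation}\label{zeq}
\Box z+\ve^{-2}Hz=F,\qquad
|F|\le C\Big(|\CL w|+[z]+\sum_\al|\eta_\al|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Substituting $z=(\Id+\ve S)^{-1}(w-\sum_\beta\eta_\beta Z_\beta)$ into the
equations for $\eta_\al$ gives a linear system of transport equations, coupled only
in the terms of order zero. It has a unique smooth solution, and this gives
\eqref{decomp}.

We apply $\CL$ to each part of $w$. By \eqref{L},
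\[
\CL z=\Box z+\ve^{-2}Hz+\ve^{-1}BP_0z+O([z]).
\]
Next, $S=O(1)$ and $\pa S=O(\ve^{-1})$. Since
$G(y_a)(d\Theta_\al,d\Theta_\al)=\om_\al^2+O(\ve)$, we also have
\[
\Box S=-\ve^{-2}\sum_\al\big(\om_\al^2S_\al e^{i\Theta_\al/\ve}+\cc\big)+O(\ve^{-1}).
\]
With \eqref{S}, this yields
\[
\CL(\ve Sz)=\ve S\Box z
-\ve^{-1}\sum_\al\big((\Id-P_\al)B_\al P_0z\,e^{i\Theta_\al/\ve}+\cc\big)+O([z]).
\]
Adding the two identities and using \eqref{resB}, we find
\[
\CL(z+\ve Sz)=(\Id+\ve S)\Box z+\ve^{-2}Hz+\ve^{-1}\sum_\al(c_\al\cdot z)\,r_\al
+O([z]).
\]
Finally, \eqref{Z} gives
\begin{align*}
\CL(\eta_\al Z_\al)&=\eta_\al\CL Z_\al
+2G^{\mu\nu}(y_a)\pa_\mu\eta_\al\pa_\nu Z_\al
+(\Box\eta_\al)Z_\al+(\pa_\mu\eta_\al)A^\mu Z_\al\\
&=-2\ve^{-1}(X_\al\eta_\al)\,r_\al+O(|\eta_\al|_2).
\end{align*}
By \eqref{decomp}, the terms of order $\ve^{-1}$ cancel in the sum. As $SH=0$, what
remains is
\[
\CL w=(\Id+\ve S)\big(\Box z+\ve^{-2}Hz\big)+O\Big([z]+\sum_\al|\eta_\al|_2\Big).
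\qedhere
\]
\end{proof}

\subsection{Estimates for the singular term and for the phase shifts}
In this subsection $G=G(y_a)$, and $z,\eta_\al,F$ are as in Lemma
\ref{lem:decomp}. Differentiating $HP_0=0$ gives $(\pa_tH)P_0=-H\pa_tP_0$. So
$(\pa_tH)P_0$ takes values in the range of $H$, where $H$ is invertible, and we may
define
\[
\Lambda=H^{-1}(\pa_tH)P_0,\qquad H\Lambda=(\pa_tH)P_0 .
\]
The next lemma is the device of \cite{LW} in the present setting.

\begin{lemma}\label{lem:energy}
For a sufficiently large constant $\lambda$, independent of $\ve$, the modified
energy
\begin{align*}
E={}&\frac12\int_\Sigma\Big(G^{00}|\pa_tz|^2-G^{ij}\pa_iz\cdot\pa_jz
+\ve^{-2}Hz\cdot z\Big)\\
&+\int_\Sigma\Lambda z\cdot G^{0\nu}\pa_\nu z+\lambda\|z\|^2
\end{align*}
satisfies $C^{-1}\|[z]\|^2\le E\le C\|[z]\|^2$ and
$\frac{d}{dt}E\le C(E+\|F\|^2)$.
\end{lemma}

\begin{proof}
The equivalence follows from (A1), \eqref{spec} and Young's inequality. Let $E_0$
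be the first of the three terms of $E$. Multiply \eqref{zeq} by $\pa_tz$ and
integrate by parts. Since $\pa G=O(1)$,
\[
\frac{d}{dt}E_0\le\frac1{2\ve^2}\int_\Sigma(\pa_tH)z\cdot z+C(E+\|F\|^2).
\]
We have $P_0(\pa_tH)P_0=0$, and $H$ is symmetric. Therefore
\[
\tfrac12(\pa_tH)z\cdot z=\Lambda z\cdot Hz+\tfrac12(\pa_tH)P^\perp z\cdot P^\perp z .
\]
After division by $\ve^2$, the second term is $O([z]^2)$. The first is singular. We
express it through the equation and integrate by parts:
\begin{align*}
\frac1{\ve^2}\int_\Sigma\Lambda z\cdot Hz
&=\int_\Sigma\Lambda z\cdot(F-\Box z)\\
&\le-\frac{d}{dt}\int_\Sigma\Lambda z\cdot G^{0\nu}\pa_\nu z+C(E+\|F\|^2).
\end{align*}
Together with $\frac d{dt}\|z\|^2\le CE$, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:phase}
The quantity $E_\al=\|\eta_\al\|_{H^1}^2+\|\Box\eta_\al\|^2$ satisfies
\begin{equation}\label{phase}
\big\||\eta_\al|_2\big\|^2\le C(E_\al+E),\qquad
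\frac{d}{dt}E_\al\le C\big(E_\al+E+\|F\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\al$ from $\eta,X,c$. Put $h=\frac12c\cdot z$, so that $X\eta=h$
and $|h|+|\pa h|\le C[z]$. Write $X=X^0(\pa_t+v^i\pa_i)$. Then
$\pa_t\eta=-v^i\pa_i\eta+h/X^0$. Differentiating this identity gives
\begin{equation}\label{elim}
|\pa_t\eta|+|\pa_i\pa_t\eta+v^j\pa_i\pa_j\eta|
+|\pa_t^2\eta-v^iv^j\pa_i\pa_j\eta|\le C\Big([z]+\sum_j|\pa_j\eta|\Big).
\end{equation}
Up to terms with the same bound, $\Box\eta$ therefore equals
$e^{ij}\pa_i\pa_j\eta$, where
\[
e^{ij}\xi_i\xi_j=G(y_a)(\hat\xi,\hat\xi),\qquad
\hat\xi=(-v^i\xi_i,\xi_1,\dots,\xi_d).
\]
The covector $\hat\xi$ annihilates $X$. This means that it is $G(q)$-orthogonal to
the timelike covector $d\Theta_\al$, so it is spacelike. As $G(y_a)=G(q)+O(\ve)$,
the matrix $-(e^{ij})$ is uniformly positive definite. Its entries are uniformly
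Lipschitz. The elliptic $H^2$ estimate on the closed manifold $\Sigma$ gives
\[
\|\eta\|_{H^2}\le C\big(\|\Box\eta\|+\|\eta\|_{H^1}+\|[z]\|\big).
\]
With \eqref{elim}, this is the first inequality in \eqref{phase}.

The transport equation gives
$\frac d{dt}\|\eta\|_{H^1}^2\le C(\|\eta\|^2_{H^1}+\|h\|_{H^1}^2)$. For the second
term of $E_\al$ we use
\[
X(\Box\eta)=\Box h+[X,\Box]\eta .
\]
The commutator is an operator of second order. Its coefficients involve at most one
derivative of $G(y_a)$, so they are bounded. Since $Hc=0$ and $H$ is symmetric,
\eqref{zeq} gives
\[
2\Box h=c\cdot\Box z+O([z])=c\cdot F+O([z]),
\]
with no singular term. Hence
\[
\frac d{dt}\|\Box\eta\|^2\le C\Big(\|\Box\eta\|^2+\|F\|^2+E+\big\||\eta|_2\big\|^2\Big),
\]
and the first inequality in \eqref{phase} finishes the proof.
\end{proof}

\subsection{The uniform energy estimate}

\begin{proposition}\label{prop:linear}
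There is a constant $C$ such that, for all small $\ve$, all $T'\le T$, all smooth
$w$ on $[0,T']\times\Sigma$ and all $t\le T'$,
\[
\|w(t)\|^2+\ve^2\|\pa w(t)\|^2\le
C\Big(\ve^{-2}\|w(0)\|^2+\|\pa w(0)\|^2+\int_0^t\|\CL w\|^2\,dt'\Big).
\]
\end{proposition}

\begin{proof}
Let $\Ef=E+\sum_\al E_\al$. By \eqref{zeq} and \eqref{phase},
$\|F\|^2\le C(\Ef+\|\CL w\|^2)$. Lemmas \ref{lem:energy} and \ref{lem:phase} then
give
\[
\frac{d}{dt}\Ef\le C\big(\Ef+\|\CL w\|^2\big).
\]
From \eqref{decomp}, \eqref{Z} and $\ve\,\pa S=O(1)$ we get
$\|w\|^2+\ve^2\|\pa w\|^2\le C\Ef$.

It remains to bound $\Ef(0)$. At $t=0$, the functions $\eta_\al$ and their spatial
derivatives vanish. So $|z|\le C|w|$, and the transport equation gives
$|\pa\eta_\al|\le C|z|$. Differentiating \eqref{decomp} gives
$|\pa z|\le C(|w|+|\pa w|)$, and \eqref{elim} gives $|\eta_\al|_2\le C[z]$. Thus
$\Ef(0)\le C(\ve^{-2}\|w(0)\|^2+\|\pa w(0)\|^2)$. Gronwall's inequality concludes
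the proof.
\end{proof}

\subsection{The proof of the main theorems}
We need the standard local theory of quasilinear wave equations
\cite[\S6.4]{Hor}, \cite[Ch.~5]{Tay}. For fixed $\ve$, the problem \eqref{sys} has
a unique smooth local solution. It can be continued as long as $y$ stays in a
compact subset of $\mathcal O$ and $\pa y$ stays bounded. Under these bounds, the
usual energy and Moser estimates give, for each integer $s\ge1$,
\begin{equation}\label{tame}
\|\pa y(t)\|_{H^s}\le C_s\Big(1+\int_0^t\big(\|\pa y\|_{H^s}
+\ve^{-2}(1+\|y\|_{H^s})\big)\,dt'\Big).
\end{equation}
The constant $C_s$ depends on $T$, the data, the compact set and the bound for
$\pa y$. It does not depend on $\ve$, which enters only through the source term
$\ve^{-2}\CV(y)$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $y$ be the local solution and $w=y-y_a$. By Proposition \ref{prop:Hilbert},
$\CP^\ve(y_a)=O(\ve^K)$, and the initial values of $w$ and $\pa_tw$ are
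$O(\ve^{K+1})$ together with their spatial derivatives. Subtracting the equations
for $y$ and $y_a$ shows that, as long as $w$ and $\pa w$ are small,
\begin{equation}\label{wtt}
|\pa_t^2w|\le C\Big(\ve^{-2}|w|+|\pa w|+\sum_i|\pa_i\pa w|+\ve^K\Big).
\end{equation}
Consequently the bound
\begin{equation}\label{boot}
|w|+|\pa w|+|\pa^2w|\le\ve^2
\end{equation}
holds strictly at $t=0$. Let $[0,T']\subset[0,T]$ be an interval on which $y$
exists and \eqref{boot} holds.

{\it Step 1. The low norm.} Taylor's formula, $\pa^2y_a=O(\ve^{-1})$ and
\eqref{boot} give
\[
|\CL w|\le C\big(\ve^K+\ve^{-2}|w|^2+|w||\pa^2w|+|\pa w|^2\big)
\le C\big(\ve^K+|w|+\ve|\pa w|\big).
\]
By Proposition \ref{prop:linear} and Gronwall's inequality,
\begin{equation}\label{low}
\|w\|+\|\pa w\|\le C\ve^{K-1}\quad\text{on }[0,T'].
\end{equation}

{\it Step 2. The high norm.} By \eqref{boot}, $y$ stays in a fixed compact subset
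of $\mathcal O$ and $\pa y$ is uniformly bounded. We have
$\|y\|_{H^s}\le C(1+\|\pa y\|_{H^{s-1}})$. Hence \eqref{tame}, Gronwall's
inequality and induction on $s$ give $\|\pa y\|_{H^s}\le C\ve^{-2s}$. Also
$\|\pa y_a\|_{H^s}\le C\ve^{-s}$. So
\begin{equation}\label{high}
\|w\|_{H^s}+\|\pa w\|_{H^s}\le C\ve^{-2s}\quad\text{on }[0,T'].
\end{equation}

{\it Step 3. Conclusion.} Take $s=d+3$, so that $H^{s/2}(\Sigma)\subset
C^1(\Sigma)$. Interpolating between \eqref{low} and \eqref{high}, with $K=2d+18$,
\[
\|w\|_{C^1(\Sigma)}+\|\pa w\|_{C^1(\Sigma)}\le C\ve^{(K-1)/2-s}\le C\ve^5 .
\]
By \eqref{wtt}, the left side of \eqref{boot} is at most $C\ve^3$, with $C$
independent of $T'$. For small $\ve$ this improves \eqref{boot}. By continuity and
the continuation criterion, $y$ exists on $[0,T]$ and $\|y-y_a\|_{C^2}\le C\ve^3$.

By \eqref{close}, the function $a_\al e^{i(\Theta_\al-\theta_\al)/\ve}-b_\al/(2i)$
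is $O(\ve)$ with all its derivatives, and $q-p$ is $O(\ve^2)$ in the same sense.
So $y_a-p-\ve\sum_\al b_\al\sin(\theta_\al/\ve)$ is $O(\ve^{2-l})$ in $C^l$ for
$l=0,1$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KR}]
By Proposition \ref{prop:ident}, existence and uniqueness for
\eqref{WD}--\eqref{WDdata} follow from Lemma \ref{lem:lwp}(i). The rest is Theorem
\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EKG}]
Since $m=1$, condition \eqref{NR} holds. Proposition \ref{prop:ident} and Theorem
\ref{thm:general} provide a solution of the reduced system \eqref{red} on
$[0,T]\times\Sigma$ with the stated estimates. By Lemma \ref{lem:gauge} it solves
\eqref{EKG}.
\end{proof}

\section{Appendix}

\subsection{Solvability of the limit system and of its linearization}
We use the following case of Leray's theorem on diagonal hyperbolic systems
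\cite{Ler}; see also \cite[Appendix IV]{CB}. Consider a system $L_nv_n=F_n$,
$n=1,\dots,n_0$, for vector-valued unknowns $v_n$ on $[0,T]\times\Sigma$. Each $L_n$
is a scalar operator of order $s_n\ge1$ which is strictly hyperbolic with respect
to $dt$. The coefficients of $L_n$ and the terms $F_n$ are smooth functions of
$(t,x)$ and of the derivatives of each $v_{n'}$ of order at most $s_{n'}-1$. Then
smooth Cauchy data determine a unique smooth solution for a positive time. If the
system is linear, the solution exists on $[0,T]$.

The operator $X_\al\Box_p$ is strictly hyperbolic when $d\theta_\al$ is timelike.
Indeed, a nonzero covector that annihilates $X_\al$ is spacelike. So the
characteristic root of $X_\al$ differs from the two roots of $\Box_p$.

\begin{lemma}\label{lem:lwp}
{\rm(i)} The problem \eqref{limit}--\eqref{limitdata} has a unique smooth solution
for a positive time.

{\rm(ii)} Let $(p,\theta,b)$ be a smooth solution on $[0,T]$. Prescribe smooth
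initial values $\pi_j,\,P_0\pa_t\pi_j\in T_p\CM$,
$a_{\al,j}\in E_\al(p)\otimes\mathbb C$ and $\eta_j=0$. Then \eqref{lin} has a
unique smooth solution on $[0,T]$ with $\pi_j\in T_p\CM$ and
$a_{\al,j}\in E_\al(p)\otimes\mathbb C$.
\end{lemma}

\begin{proof}
(i) Extend $P_\al$ and $\om_\al$ to a neighbourhood of $\CM$ by composing with
$\Pi$. Every solution of \eqref{limit} satisfies
\begin{align}
\Box_pp&=G^{\mu\nu}D^2\Pi(p)[\pa_\mu p,\pa_\nu p]-P_0\langle\CN\rangle,\label{ext1}\\
2X_\al b_\al&=2(X_\al P_\al)b_\al
-P_\al\big(\Box_p\theta_\al-\pa_\mu\theta_\al\CQ^\mu\big)b_\al,\label{ext2}\\
\Box_p\CG_\al&=0,\label{ext3}
\end{align}
with $\CG_\al$ formed from $(p,\theta)$. When \eqref{ext3} is expanded, second
derivatives of $p$ occur only through $\Box_pp$, which we replace by the right side
of \eqref{ext1}. The equation becomes
\[
2X_\al\Box_p\theta_\al=\text{a smooth function of }
(t,x,p,\pa p,\pa\theta,\pa^2\theta,b).
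\]
We now have a system of Leray's form, of orders $2$, $1$ and $3$ in $p$, $b$ and
$\theta$. Its data are given by \eqref{limitdata} and by
$\CG_\al=\pa_t\CG_\al=0$ at $t=0$. The last two conditions determine
$\pa_t\theta_\al$ and $\pa_t^2\theta_\al$. This gives uniqueness, and a local
solution of \eqref{ext1}--\eqref{ext3} without the pointwise constraints.

We check these constraints. Let $\zeta=p-\Pi(p)$. By \eqref{ext1}, $\Box_p\zeta$ is
a smooth function of $(t,x,p,\pa p,\pa\theta,b)$. It vanishes if $p\in\CM$ and all
$\pa_\mu p$ are tangent, because $D^2\Pi$ maps pairs of tangent vectors to normal
vectors. Hence $|\Box_p\zeta|\le C(|\zeta|+|\pa\zeta|)$. As $\zeta$ has zero Cauchy
data, $\zeta=0$, and the tangential part of \eqref{ext1} is the first line of
\eqref{limit}. Next, \eqref{ext2} implies
\[
X_\al\big((\Id-P_\al)b_\al\big)=-(X_\al P_\al)(\Id-P_\al)b_\al .
\]
So $b_\al\in E_\al(p)$, and applying $P_\al$ to \eqref{ext2} gives the last line of
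\eqref{limit}. Finally $\CG_\al=0$, by \eqref{ext3} and the choice of data.

(ii) Drop the index $j$. For a tangent field $\pi$ we have
\[
\Box_p\pi=P_0\Box_p\pi+2G^{\mu\nu}\pa_\mu P_0\,\pa_\nu\pi+(\Box_pP_0)\pi,
\]
and for $a_\al\in E_\al\otimes\mathbb C$ we have
$X_\al a_\al=P_\al X_\al a_\al+(X_\al P_\al)a_\al$. Insert $P_0\Box_p\pi$ and
$P_\al X_\al a_\al$ from \eqref{lin} into these identities. Apply $\Box_p$ to the
first line of \eqref{lin} and eliminate $\Box_p\pi$. The result is a linear system
of Leray's form, again of orders $2$, $1$ and $3$.

Complete the data by $P^\perp\pa_t\pi=(\pa_tP_0)\pi$, and by requiring that the
first line of \eqref{lin} and its time derivative hold at $t=0$. The system then
has a unique smooth solution on $[0,T]$. As in (i), each of the quantities
\[
P^\perp\pi,\qquad(\Id-P_\al)a_\al,\qquad 2X_\al\eta_\al-c_\al\cdot\pi-f_\al
\]
solves a homogeneous linear wave or transport equation with zero data. They
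vanish, and \eqref{lin} follows.
\end{proof}

\subsection{Propagation of the gauge}

\begin{lemma}\label{lem:gauge}
Let $(g,\varphi)$ be a smooth solution of \eqref{red} on $[0,T]\times\Sigma$, with
$dt$ timelike and with the data chosen in Subsection \ref{sec:general}. Then
$\CW=0$, and $(g,\varphi)$ solves \eqref{EKG} with the data
$(\gamma,\kappa,0,\varphi_1)$.
\end{lemma}

\begin{proof}
We apply the classical argument \cite[Ch.~VI]{CB}. The Klein--Gordon equation makes
the stress tensor $\mathcal T$ of $\varphi$ divergence free. The contracted Bianchi
identity and \eqref{red} then give a homogeneous linear wave equation for $\CW$.

At $t=0$, the metrics $g$ and $\bar g$ agree together with their first derivatives.
So $\CW=0$ there, $\pa_t$ is the unit normal, and $g$ induces $(\gamma,\kappa)$.
Since $\varphi=0$ at $t=0$, we have $\mathcal T(\pa_t,\pa_t)=\frac12\varphi_1^2$ and
$\mathcal T(\pa_t,\pa_i)=0$. These are the values for the dust in \eqref{ED}. The
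constraint equations for \eqref{EKG} therefore hold, because those for \eqref{ED}
do. The constraints, \eqref{red} and $\CW|_{t=0}=0$ imply $\pa_t\CW|_{t=0}=0$.
Hence $\CW=0$, and \eqref{red} reduces to \eqref{EKG}.
\end{proof}

\end{document}
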